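# The Kato square root problem with drift under doubling and Poincaré inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kato square root estimate for $T+\nabla^*A\nabla$, where $T$ is a skew-adjoint drift and $A$ is bounded, measurable, complex and accretive. We assume doubling, cutoff functions, a Poincaré inequality and one condition that does not involve $A$. That condition is also necessary. Nyström's kinetic Kato theorem is a special case. We also obtain kinetic operators with degenerate weights and Lipschitz velocity maps, and Hörmander operators with drift of any step. Without drift, we obtain the homogeneous Kato estimate on every complete doubling space with a 2-Poincaré inequality.

## 1. Introduction

### 1.1 Previous results

Let $T=\partial_t+v\cdot\nabla_x$ and $H=T-\operatorname{div}_v(A\nabla_v)$ on $L^2(\mathbb R^{1+2n})$ with Lebesgue measure. Nyström [N] proved that
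$$\|H^{1/2}u\|\approx\|\nabla_vu\|+\||T|^{1/2}u\|$$
for all bounded measurable accretive $A$. This extends the elliptic theorem [AHLMT] and the parabolic theorem [AEN]. The latter was extended to $A_2$ weights in [AtEN]. Nyström's proof uses convolution on the Kolmogorov group and higher-order estimates for a Rockland operator.

Even without drift, the known results need considerable structure.

- Bandara, ter Elst and McIntosh [BEM] treat subelliptic operators on Lie groups. Their homogeneous estimate requires a local direct product of a compact and a nilpotent group.
- Auscher, Morris and Rosén [AMR] prove a weighted inhomogeneous estimate on manifolds with lower bounds on both Ricci curvature and injectivity radius.
- Brocchi and Rosén [BR] address McIntosh's question about homogeneous estimates on manifolds. They prove the weighted homogeneous estimate on $\mathbb R^k\times N$ with $N$ closed, and inhomogeneous estimates on locally cylindrical manifolds.

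These three papers also treat Dirac-type operators or lower-order terms, which we do not consider. We show that the square root estimate itself needs no group, coordinates or curvature bound.

### 1.2 The theorem

Let $(M,d)$ be a separable metric space with a Borel measure $\mu$, and let $\|\cdot\|$ denote the $L^2(\mu)$ norm. Let $\nabla$ be a closed operator from $L^2(M)$ to $L^2(M;\mathcal K)$, where $\mathcal K$ is a finite-dimensional Hilbert space. Vector bundles are included by measurable trivialization. Let $T$ be skew-adjoint on $L^2(M)$, and assume that
$$V=D(\nabla)\cap D(|T|^{1/2})$$
is dense in $L^2$. For $0<\lambda\le\infty$ put
$$E(u)^2=\|\nabla u\|^2+\||T|^{1/2}u\|^2,\qquad \|u\|_\lambda^2=\lambda^{-2}\|u\|^2+E(u)^2 .$$
Let $\mathfrak t(u,v)$ be the continuous extension of $\langle Tu,v\rangle$ to $D(|T|^{1/2})$.

A *multiplier* is a bounded real function $\chi\in D(\nabla)\cap D(T)$, with $\nabla\chi$ and $T\chi$ bounded, such that multiplication by $\chi$ preserves $D(\nabla)$ and $D(T)$ and
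$$\nabla(\chi u)=\chi\nabla u+u\nabla\chi,\qquad T(\chi u)=\chi Tu+uT\chi .$$
Fix $r_0\in(0,\infty]$, $C_0\ge1$, $\sigma\ge2$ and $p\in[1,2)$. We write $u_B$ for the mean of $u$ over $B$, and assume the following for every ball $B$ of radius $r<r_0$.

**(H1)** $0<\mu(2B)\le C_0\mu(B)<\infty$.

**(H2)** There is a multiplier $\chi$ with $1_B\le\chi\le1_{\sigma B}$ and $r|\nabla\chi|+r^2|T\chi|\le C_01_{\sigma B\setminus B}$.

**(H3)** For $q\in\{p,2\}$, $u\in D(\nabla)$ and $w\in D(T)$,
$$\|u-u_B\|_{L^q(B)}\le C_0\big\|\,r|\nabla u|+|u-w|+r^2|Tw|\,\big\|_{L^q(\sigma B)}.$$

The remaining condition is:

**(K)** For $u\in V$ and $0<\lambda<r_0$,
$$\||T|^{1/2}u\|\le C_0\Big(\lambda^{-1}\|u\|+\|\nabla u\|+\sup_{\|v\|_\lambda\le1}|\mathfrak t(u,v)|\Big).$$

When $T=0$, (H3) is the usual Poincaré inequality and (K) is trivial.

Let $A:M\to\mathcal L(\mathcal K)$ be measurable, with $|A\xi|\le a_1|\xi|$ and $\operatorname{Re}\langle A\xi,\xi\rangle\ge a_0|\xi|^2$, where $a_0>0$. Set
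$$\mathfrak a(u,v)=\langle A\nabla u,\nabla v\rangle+\mathfrak t(u,v).$$
For $u\in V$ and $f\in L^2$, we write $u\in D(H)$ and $Hu=f$ if $\mathfrak a(u,v)=\langle f,v\rangle$ for all $v\in V$.

**Theorem 1.** *Assume (H1)–(H3). If (K) holds, then for every such $A$ the operator $H$ is maximal accretive, $D(H^{1/2})=D(H^{*1/2})=V$, and*
$$r_0^{-1}\|u\|+\|H^{1/2}u\|\approx\|u\|_{r_0}\approx r_0^{-1}\|u\|+\|H^{*1/2}u\|.$$
*The constants depend only on $C_0,\sigma,p,a_0,a_1$. Conversely, if this conclusion holds for one $A$, then (K) holds with some constant.*

For $r_0=\infty$ the conclusion is the *homogeneous estimate* $\|H^{1/2}u\|\approx E(u)$. For $r_0<\infty$ we call it the *inhomogeneous estimate*.

### 1.3 Consequences

A *PI space* is a complete metric space with a doubling measure and a weak $(1,2)$-Poincaré inequality. Its gradient may be any closed operator that has the boundedly supported Lipschitz functions as a core, obeys the product rule, and has length comparable to the pointwise Lipschitz constant. Cheeger's differential [Ch] always provides one. In the examples below, the usual gradient qualifies.

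**Corollary 2 (rough kinetic operators).** *Let $\Omega$ be a PI space and $n\ge0$. Let $b:\Omega\to\mathbb R^n$ be Lipschitz, and suppose that for some $c_b>0$,*
$$\operatorname*{osc}_{B(v,r)}e\cdot b\ge c_b\,r\qquad(v\in\Omega,\ |e|=1,\ r<r_0).\tag{1.1}$$
*Then the conclusion of Theorem 1 holds on $\mathbb R\times\mathbb R^n\times\Omega$ for*
$$H=\partial_t+b(v)\cdot\nabla_x+\nabla_v^*A(t,x,v)\nabla_v .$$

The theorem of [N] is the case $\Omega=(\mathbb R^n,dv)$, $b(v)=\pm v$, $r_0=\infty$. More generally, the homogeneous estimate holds on $L^2(\omega(v)\,dt\,dx\,dv)$ for
$$\partial_t+b(v)\cdot\nabla_x-\omega^{-1}\operatorname{div}_v(\omega A\nabla_v),$$
for every bi-Lipschitz $b:\mathbb R^n\to\mathbb R^n$ and every 2-admissible weight $\omega$. This includes all $A_2$ weights. The case $n=0$ is the parabolic problem over any PI space.

**Corollary 3 (Hörmander operators with drift).** *Let $X_0,\dots,X_J$ be smooth real bracket-generating vector fields on a connected manifold $M$ with a smooth positive measure $\mu$, and let $\operatorname{div}_\mu X_0=0$. Suppose that $M$ is covered by the images of one compact set under diffeomorphisms preserving $\mu$ and every $X_j$. Then the inhomogeneous estimate holds for*
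$$H=X_0+\sum_{i,j=1}^JX_i^*a_{ij}X_j .$$
*The homogeneous estimate holds if $M$ is a homogeneous Lie group with Haar measure and the fields are left-invariant, with $X_0$ of degree two and the others of degree one.*

The first assertion covers all closed manifolds. The second covers Kolmogorov operators of every step, such as
$$\partial_t+x_1\cdot\nabla_{x_2}+\dots+x_{s-1}\cdot\nabla_{x_s}-\operatorname{div}_{x_1}(A\nabla_{x_1}).$$

**Corollary 4 (no drift).** *On every PI space, $\|(\nabla^*A\nabla)^{1/2}u\|\approx\|\nabla u\|$. This includes complete manifolds with $\operatorname{Ric}\ge0$ and subelliptic operators on connected Lie groups of polynomial growth. On complete manifolds with Ricci curvature bounded below, the inhomogeneous estimate holds with no assumption on the injectivity radius.*

### 1.4 Method

The usual proofs approximate the gradient by constant vectors. In our setting constant vectors have no useful meaning, and the number of independent directions can change with location and scale. We instead use downward induction on the number of harmonic functions that stay uniformly independent on a tree of dyadic cubes. The estimate for $m+1$ functions gives a principal part approximation for $m$ functions. A stopping time argument then gives the estimate for $m$ functions.

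Several ingredients are borrowed.

- The stopping time with cones comes from [AHLMT]. See [Ro] for a matrix-weighted version.
- The dimension bound adapts Colding–Minicozzi [CM] and Kleiner [Kl]. Maximal independent families appear in [Ch].
- Our local square function resembles the harmonic Dorronsoro coefficients of [Hy].
- The operator-theoretic reduction, and the verification of (K) in Corollary 2, follow [N].

**Conventions.** A constant is *structural* if it depends only on $C_0,\sigma,p,a_0,a_1$. In Sections 2–5, all cubes and balls have size at most a small structural multiple of $r_0$, so (H1)–(H3) apply to the dilates that occur. An *$r$-net* of a set is a maximal subset with mutual distances at least $r$. Balls of radius $Cr$ centred on an $r$-net have bounded overlap.

## 2. Reduction to a local square function

Let $F$ be totally bounded and $F^r=\{x:d(x,F)<r\}$. There is a multiplier $\chi$ with
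$$1_F\le\chi\le1_{F^r},\qquad r|\nabla\chi|+r^2|T\chi|\lesssim1_{F^r\setminus F}.\tag{2.1}$$
Indeed, take $\chi=1-\prod_i(1-\chi_i)$, where the $\chi_i$ come from (H2) on an $(r/\sigma)$-net of $F$.

**Lemma 2.1.** *Assume (K), and let $0<\lambda<r_0$. Then*
$$\|u\|_\lambda\lesssim\sup_{\|v\|_\lambda\le1}|\lambda^{-2}\langle u,v\rangle+\mathfrak a(u,v)|.\tag{2.2}$$
*The operator $H$ is maximal accretive, $D(H)$ is dense in $V$, and $H^*$ is the operator defined by $(A^*,-T)$. For $u\in V$ and $u_\lambda=(1+\lambda^2H)^{-1}u$,*
$$\|u_\lambda-u\|_\lambda+\lambda\|Hu_\lambda\|\lesssim E(u).\tag{2.3}$$

*Proof.* Call the supremum $S$. Testing with $u$ gives $\lambda^{-2}\|u\|^2+a_0\|\nabla u\|^2\le S\|u\|_\lambda$. The supremum in (K) is at most $S+\lambda^{-1}\|u\|+a_1\|\nabla u\|$. Thus $\|u\|_\lambda\lesssim S+(S\|u\|_\lambda)^{1/2}$, which proves (2.2).

The same bound holds for the adjoint form. Hence $\lambda^{-2}+\mathfrak a$ defines an isomorphism from $V$ onto its antidual $V^*$, and its adjoint is defined by $(A^*,-T)$. Since $\operatorname{Re}\mathfrak a(u,u)\ge0$ and $L^2$ is dense in $V^*$, the assertions about $H$ follow.

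Finally, $g=u_\lambda-u=-\lambda^2Hu_\lambda$ satisfies $\lambda^{-2}\langle g,v\rangle+\mathfrak a(g,v)=-\mathfrak a(u,v)$. So (2.2) gives (2.3). ∎

**Proposition 2.2.** *Under (H1)–(H3) and (K), there is a structural $c>0$ such that*
$$\int_0^{cr_0}\|\lambda H(1+\lambda^2H)^{-1}u\|^2\,\frac{d\lambda}\lambda\lesssim E(u)^2\qquad(u\in V).$$

*Proof of Theorem 1, given Proposition 2.2.* For a maximal accretive operator, the same integral over $(0,\infty)$ is comparable to $\|H^{1/2}u\|^2$, with universal constants. This is McIntosh's quadratic estimate; see [Ha, Chapter 7] or [N, Lemma 4.1]. The range $\lambda>cr_0$ contributes at most $Cr_0^{-2}\|u\|^2$. Thus $\|H^{1/2}u\|\lesssim\|u\|_{r_0}$ on $D(H)$. By density and closedness, $V\subset D(H^{1/2})$ and the bound holds on $V$. The same is true for $H^*$.

For $u\in D(H)$ and $v\in V$ we have $\mathfrak a(u,v)=\langle H^{1/2}u,H^{*1/2}v\rangle$. Hence (2.2) gives $\|u\|_\lambda\lesssim\lambda^{-1}\|u\|+\|H^{1/2}u\|$. Let $\lambda\uparrow r_0$. Since $D(H)$ is a core for $H^{1/2}$, we obtain the lower bound and $D(H^{1/2})\subset V$. The adjoint is treated in the same way.

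For the converse, put $L=\lambda^{-2}+H$ with $\lambda<r_0$. Maximal accretivity gives $\|L^{1/2}u\|\approx\lambda^{-1}\|u\|+\|H^{1/2}u\|$; see the proof of [N, Corollary 9.1]. The assumed conclusion therefore gives $\|L^{1/2}u\|\approx\|u\|_\lambda\approx\|L^{*1/2}u\|$. Testing with $v=(L^*)^{-1/2}L^{1/2}u$ proves (2.2) on $D(H)$, hence on $V$. Finally, (2.2) implies (K). ∎

From now until Section 6 we assume (H1)–(H3) and (K).

For $w=w_0+c\in D(H)\oplus\mathbb C$, write $Hw=Hw_0$ and $\nabla w=\nabla w_0$. For a ball $B$ of radius $r$, define a seminorm by
$$\phi_B(u)^2=\inf_{w\in D(H)\oplus\mathbb C}\Big(r^{-2}\|u-w\|_{L^2(B)}^2+r^2\|Hw\|_{L^2(B)}^2\Big).$$
Then
$$\phi_B(u)\le r^{-1}\|u-u_B\|_{L^2(B)},\qquad \phi_B(u)\le r\|Hu\|_{L^2(B)}\ \text{ if }u\in D(H).\tag{2.4}$$

**Lemma 2.3.** *Let $B_i=B(x_i,r)$, where $\{x_i\}$ is an $r$-net of $M$. If $\lambda\approx r$, then*
$$\|\lambda H(1+\lambda^2H)^{-1}u\|^2\lesssim\sum_i\phi_{5B_i}(u)^2 .$$

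*Proof.* A multiplier $\psi$ acts boundedly on $D(|T|^{1/2})$, by interpolation between $L^2$ and $D(T)$. So the identity $\mathfrak t(\psi w,v)=\mathfrak t(w,\psi v)+\langle wT\psi,v\rangle$ extends from $D(T)$ to that space. For $w\in D(H)\oplus\mathbb C$ and $v\in V$, it follows that
$$\mathfrak a(\psi w,v)=\langle\psi Hw,v\rangle+\int I(w,\psi,v)\,d\mu,\tag{2.5}$$
where
$$I(w,\psi,v)=wA\nabla\psi\cdot\overline{\nabla v}-A\nabla w\cdot\overline{v\nabla\psi}+w\,(T\psi)\,\overline v .$$
For constant $w$, (2.5) is immediate from the definition of $\mathfrak a$.

Let $\psi$ be the cutoff (2.1) for a ball $B$ of radius $r$, and take $v=\psi w$. Using $\psi\nabla w=\nabla v-w\nabla\psi$, accretivity and Young's inequality, we get
$$\|\nabla w\|_{L^2(B)}\lesssim r^{-1}\|w\|_{L^2(2B)}+r\|Hw\|_{L^2(2B)}.\tag{2.6}$$

Choose any $w_i\in D(H)\oplus\mathbb C$ for which the numbers
$$e_i^2=r^{-2}\|u-w_i\|_{L^2(5B_i)}^2+r^2\|Hw_i\|_{L^2(5B_i)}^2$$
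are summable. It suffices to prove the lemma with $\sum e_i^2$ on the right.

Let $\chi_i$ be the cutoff (2.1) for $B_i$, and put $\psi_i=\chi_i\prod_{j<i}(1-\chi_j)$. Then $\sum\psi_i=1$, $\sum\nabla\psi_i=0$ and $\sum T\psi_i=0$. Also $\psi_i+r|\nabla\psi_i|+r^2|T\psi_i|\lesssim1_{2B_i}$.

Let $\|g\|=1$ and $v=(1+\lambda^2H^*)^{-1}g$. Accretivity gives $\|v\|+\lambda\|\nabla v\|+\lambda^2\|H^*v\|\lesssim1$. By (2.5),
$$\langle u,H^*v\rangle=\sum_i\langle\psi_i(u-w_i),H^*v\rangle+\sum_i\langle\psi_iHw_i,v\rangle+\int\sum_iI(w_i,\psi_i,v)\,d\mu .$$
All sums converge absolutely, by (2.6) and bounded overlap. The first two are bounded by $Cr^{-1}(\sum e_i^2)^{1/2}$.

On $B_j$ we may replace $w_i$ by $w_i-w_j$ in the last sum. Only boundedly many $i$ contribute there, and for those $2B_j\subset5B_i$. By (2.6),
$$r^{-1}\|w_i-w_j\|_{L^2(B_j)}+\|\nabla(w_i-w_j)\|_{L^2(B_j)}\lesssim e_i+e_j .$$
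So the last term obeys the same bound as the first two. Since $\langle u,H^*v\rangle=\langle H(1+\lambda^2H)^{-1}u,g\rangle$, the lemma follows. ∎

## 3. A local energy on dyadic boxes

### 3.1 Extension

The energy $E$ is nonlocal. We localize it by adding a variable $s\ge0$. Let
$$\mathcal W=\{U\in H^1((0,\infty);L^2)\cap L^2((0,\infty);D(T)):U(0)\in D(\nabla)\}.$$
Give $M\times[0,\infty)$ the measure $\nu$ that equals $\mu$ on $\{s=0\}$ and $\mu\otimes ds$ on $\{s>0\}$. Put
$$DU=\nabla U(0)\ \text{ on }\{s=0\},\qquad DU=(\partial_sU,TU)\ \text{ on }\{s>0\}.$$
Write $\Gamma_U(F)=\int_F|DU|^2d\nu$, and let $\mathcal E(U)$ be the total mass of $\Gamma_U$.

We have the trace inequality
$$E(U(0))^2\le\mathcal E(U).\tag{3.1}$$
It follows from $\||T|^{1/2}U(0)\|^2=-2\operatorname{Re}\int_0^\infty\langle\partial_sU,|T|U\rangle\,ds$, applied first to spectral truncations of $U$. In the other direction, the spectral theorem shows that for $u\in V$,
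$$\operatorname{Ext}_\lambda u(s):=(1-s/\lambda^2)_+e^{-s|T|}u\quad\text{satisfies}\quad\mathcal E(\operatorname{Ext}_\lambda u)\lesssim\|u\|_\lambda^2 .\tag{3.2}$$

Let $U\in\mathcal W$ and $u=U(0)$, and let $B$ have radius $r$. Apply (H3) with $w=r^{-2}\int_0^{r^2}U(s)\,ds$. Cauchy–Schwarz in $s$ gives, for $q\in\{p,2\}$,
$$\|u-u_B\|_{L^q(B)}\lesssim r\|G_r\|_{L^q(\sigma B)},\qquad G_r^2:=|\nabla u|^2+\int_0^{r^2}|DU|^2ds .\tag{3.3}$$

Put $\widehat B=B\times[0,r^2)$. Let $\eta_B(x,s)=\chi(x)\vartheta(s)$, where $\chi$ is the cutoff (2.1) for $B$ and $\vartheta$ decreases linearly from 1 to 0 on $[r^2,4r^2]$. On $\widehat B$ we have $\eta_B=1$ and $D\eta_B=0$. Both functions vanish off $\widehat{2B}$. For $c\in\mathbb C$ and $0<\varepsilon\le1$,
$$\int|U-c|^2|D\eta_B|^2d\nu\lesssim r^{-2}\int_{2B}|u-c|^2d\mu+\varepsilon^2\Gamma_U(\widehat{2B})+\Gamma_U\big(2B\times[\varepsilon^2r^2,4r^2)\big).\tag{3.4}$$
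Indeed, $|D\eta_B|\lesssim r^{-1}$ on $\{s=0\}$ and $|D\eta_B|\lesssim r^{-2}$ on $\{s>0\}$, while for $s<4r^2$,
$$|U(s)-u|^2\le2\varepsilon^2r^2\int_0^{\varepsilon^2r^2}|\partial_sU|^2+8r^2\int_{\varepsilon^2r^2}^{4r^2}|\partial_sU|^2 .$$

### 3.2 Cubes

We use a finite version of the standard constructions [Chr, HyK]. Fix finitely many consecutive integers $k$, and for each choose any $10^{-k}$-net $\mathcal N_k$ of $M$. Attach each point of $M$ to a nearest point of the finest net. Attach each point of $\mathcal N_{k+1}$ to a nearest point of $\mathcal N_k$. Break ties by an enumeration.

The cube $Q$ with centre $z_Q\in\mathcal N_k$ and side $\ell(Q)=10^{-k}$ consists of the points whose chain passes through $z_Q$. Every point is within $\frac{10}9 10^{-k}$ of its ancestor in $\mathcal N_k$. Since $\frac14+\frac19<\frac12$,
$$B(z_Q,\ell(Q)/4)\subset Q\subset B(z_Q,2\ell(Q)).$$
The notation $R\subset Q$ means that $R$ equals $Q$ or descends from it. Let $\mathcal D_n(Q)$ be the set of descendants $n$ generations below $Q$; it is empty if that generation does not exist. Every cube has finitely many subcubes. No constant below depends on the nets or on the number of generations.

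Set
$$\widehat Q=Q\times[0,\ell(Q)^2),\qquad Q^*=\widehat{B(z_Q,6\sigma\ell(Q))},\qquad\mathcal E_Q(U)=\Gamma_U(\widehat Q).$$
We also write $\mathcal E$ and $\mathcal E_Q$ for the associated sesquilinear forms. The boxes $\widehat Q$ are nested or disjoint, and $R\subset Q$ implies $R^*\subset Q^*$.

*Small boundaries.* Call $R\subset Q$ a *boundary cube* if $d(R,M\setminus Q)<\ell(R)$. Ancestors in $Q$ of boundary cubes are boundary cubes. The grandchild of $R$ containing $z_R$ is not a boundary cube, and it has measure at least $c\mu(R)$. Hence
$$\sum_{\text{boundary }R\in\mathcal D_n(Q)}\mu(R)\le(1-c)^{\lfloor n/2\rfloor}\mu(Q).\tag{3.5}$$

*Whitney cubes.* Put $\varrho(x)=\min\{d(x,M\setminus Q),\ell(Q)\}$. Call $R\subset Q$ *interior* if $\varrho(z_R)\ge12\sigma\ell(R)$. Subcubes of interior cubes are interior, and $Q$ is not interior. The maximal interior cubes are the *Whitney cubes* of $Q$.

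For a Whitney cube $S$ we have $S^*\subset\widehat Q$, and $\varrho\approx\ell(S)$ on the base of $S^*$. Thus the boxes $S^*$ have bounded overlap. Moreover, the base of $S^*$ meets boundedly many Whitney cubes, each comparable to $S$ in side and measure.

### 3.3 The dyadic statement

For $U\in\mathcal W$, put $\phi_R(U)=\phi_B(U(0))$ with $B=B(z_R,\ell(R)/(8\sigma))$. By (2.4) and (3.3),
$$\phi_R(U)^2\lesssim\Gamma_U\big(B(z_R,\ell(R)/8)\times[0,\ell(R)^2)\big)\le\mathcal E_R(U).\tag{3.6}$$
A family $\mathcal A$ of cubes is *$K$-good* if
$$\sum_{R\in\mathcal A,\ R\subset P}\phi_R(U)^2\le K\,\mathcal E_P(U)\qquad\text{for all cubes }P\text{ and all }U\in\mathcal W .$$
We use three facts.

* The cubes from $n$ generations form a $Cn$-good family, by (3.6).
* A union of $K$-good families lying in pairwise disjoint cubes is $K$-good.
* The non-interior subcubes of a cube form a $C$-good family. For such $R$ we have $\varrho\approx\ell(R)$ on $B(z_R,\ell(R)/8)$, so the sets in (3.6) have bounded overlap.

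**Proposition 3.1.** *The family of all cubes is $K$-good for a structural $K$.*

*Proof of Proposition 2.2, given Proposition 3.1.* For $10^{-k-1}<\lambda\le10^{-k}$, apply Lemma 2.3 with $r=10^{-k}/(40\sigma)$. By doubling, the $r$-net splits into a bounded number of $10^{-k}$-separated sets. Extend each of these to a $10^{-k}$-net.

For any finite range of $k$, this produces a bounded number of dyadic systems such that each $\phi_{5B_i}$ is a $\phi_R$ in one of them. The integral over the corresponding range of $\lambda$ is therefore at most $C\mathcal E(U)$ whenever $U(0)=u$. Take $U=\operatorname{Ext}_\rho u$, let $\rho\to\infty$, and then exhaust the range of $k$. ∎

## 4. Harmonic functions

Let $\mathcal W_0(Q)$ consist of the $U\in\mathcal W$ such that $U$ and $DU$ vanish $\nu$-a.e. off $\widehat Q$. Integration in $s$ gives
$$\sup_s\|U(s)\|\le\ell(Q)\,\mathcal E(U)^{1/2}\qquad(U\in\mathcal W_0(Q)).\tag{4.1}$$
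Since $\nabla$ and $T$ are closed, $(\mathcal W_0(Q),\mathcal E)$ is a Hilbert space. Let $\pi_Q:\mathcal W\to\mathcal W_0(Q)$ be the $\mathcal E$-orthogonal projection. Then $\mathcal E_Q(U)=\mathcal E(\pi_QU)+\mathcal E_Q(U-\pi_QU)$.

Call $h\in\mathcal W$ *harmonic in $Q$* if $\pi_Qh=0$. This notion does not involve $A$, and it passes to subcubes. If $\widehat{2B}\subset\widehat Q$, testing with $\eta_B^2(h-c)$ gives
$$\Gamma_h(\widehat B)\le4\int|h-c|^2|D\eta_B|^2d\nu .\tag{4.2}$$

**Lemma 4.1 (non-concentration).** *There are structural $\delta_0,\theta_0>0$ with the following property. Let $h$ be harmonic in $Q$. Let $\mathcal F$ be a family of disjoint interior subcubes of $Q$ that covers at most a fraction $\delta_0$ of the measure of each Whitney cube. Then*
$$\sum_{R\in\mathcal F}\mathcal E_R(h)\le(1-\theta_0)\mathcal E_Q(h).$$

*Proof.* Put $u=h(0)$, $F=\bigcup_{\mathcal F}R$ and $\widehat F=\bigcup_{\mathcal F}\widehat R$. Fix a Whitney cube $S$. Let $r=2\ell(S)$, $B=B(z_S,r)$ and $0<\varepsilon<1/\sigma$.

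Cover $2B$ by balls $B_i$ of radius $\varepsilon r$ centred on a net of $2B$. Use (3.3) with $q=2$ on each $B_i$. Bound $|u_{B_i}-u_{3B}|$ by doubling and (3.3) with $q=p$ on $3B$. This gives
$$r^{-2}\int_{2B}|u-u_{3B}|^2\le C\varepsilon^2\Gamma_h(S^*)+C_\varepsilon\,\mu(B)^{1-2/p}\|G_{3r}\|_{L^p(3\sigma B)}^2 .$$
We have $\mu(F\cap3\sigma B)\lesssim\delta_0\mu(B)$. By Hölder's inequality on $F$ and on its complement, the last term is at most
$$C_\varepsilon\Gamma_h(S^*\setminus\widehat F)+C_\varepsilon\delta_0^{2/p-1}\Gamma_h(S^*).$$

If $\delta_0$ is small in terms of $\varepsilon$, doubling forces each $R\in\mathcal F$ that meets $2B$ to have $\ell(R)\le\varepsilon r$. Then $2B\times[\varepsilon^2r^2,4r^2)$ is disjoint from $\widehat F$. By (4.2) and (3.4),
$$\mathcal E_S(h)\le C_\varepsilon\Gamma_h(S^*\setminus\widehat F)+\big(C\varepsilon^2+C_\varepsilon\delta_0^{2/p-1}\big)\Gamma_h(S^*).$$
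Sum over $S$, and choose first $\varepsilon$ and then $\delta_0$ small. We obtain
$$\Gamma_h(\widehat F)\le C\big(\mathcal E_Q(h)-\Gamma_h(\widehat F)\big)+\tfrac12\mathcal E_Q(h),$$
which proves the lemma. ∎

**Lemma 4.2 (compactness).** *For every $\varepsilon>0$ there are integers $n\ge2$ and $N\ge1$ with the following property. For every cube $Q$, the inequality*
$$\Gamma_h\big(B(z_Q,\ell(Q)/8)\times[0,10^{-2n}\ell(Q)^2)\big)\le\varepsilon\,\mathcal E_Q(h)$$
*holds on a subspace of codimension at most $N$ in the space of functions harmonic in $Q$.*

*Proof.* Write $\ell=\ell(Q)$ and $u=h(0)$. Let $0<\kappa<1/(100\sigma)$, and put $r_j=\kappa^{2j}\ell$ for $1\le j\le J$. The intervals $[\kappa^2r_j^2,4r_j^2)$ are disjoint. So for some $j$, which may depend on $h$,
$$\Gamma_h\big(Q\times[\kappa^2r_j^2,4r_j^2)\big)\le\mathcal E_Q(h)/J .$$
Sum (4.2) and (3.4), with $c=0$ and parameter $\kappa$, over an $r_j$-net of $B(z_Q,\ell/8)$. Since $r_J\le r_j$, this gives
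$$\Gamma_h\big(B(z_Q,\ell/8)\times[0,r_J^2)\big)\lesssim r_J^{-2}\int_{B(z_Q,\ell/6)}|u|^2+(\kappa^2+J^{-1})\mathcal E_Q(h).$$
Cover $B(z_Q,\ell/6)$ by balls of radius $\kappa r_J$ centred on a net. There are at most $N=N(\kappa,J)$ of them, and they do not depend on $h$. If $u$ has mean zero on each, (3.3) bounds the first term on the right by $C\kappa^2\mathcal E_Q(h)$. Choose $\kappa$ small, $J$ large, and $n$ with $10^{-n}\le\kappa^{2J}$. ∎

## 5. Induction on the number of independent functions

A *tree with top $Q_0$* is a family $\mathcal T$ of subcubes of $Q_0$ such that $R\in\mathcal T$ and $R\subset P\subset Q_0$ imply $P\in\mathcal T$.

It has *type $(m,\Lambda)$* if there is $f=(f_1,\dots,f_m)$, harmonic in $Q_0$, such that
$$\Lambda^{-1}|a|^2\mu(R)\le\mathcal E_R(a\cdot f)\le\Gamma_{a\cdot f}(R^*)\le\Lambda|a|^2\mu(R)\qquad(R\in\mathcal T,\ a\in\mathbb C^m).\tag{5.1}$$
Here $a\cdot f=\sum a_if_i$. The part of $\mathcal T$ below any of its cubes has the same type. Every tree has type $(0,1)$.

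Consider the following statements.

**$(\mathrm G_m)$** For each $\Lambda$ there is $K$ such that every tree of type $(m,\Lambda)$ is $K$-good.

**$(\mathrm G'_m)$** For each $\Lambda$ and $\delta>0$ there is $K$ such that every tree of type $(m,\Lambda)$ becomes $K$-good after deleting some of its cubes together with their subcubes. The cubes chosen are disjoint and have total measure at most $\delta\mu(Q_0)$.

Clearly $(\mathrm G_m)$ implies $(\mathrm G'_m)$, and $(\mathrm G_0)$ is Proposition 3.1. The next two lemmas therefore complete the proof of Theorem 1.

**Lemma 5.1.** *$(\mathrm G'_m)$ holds for some structural $m\ge1$.*

*Proof.* If $n\ge2$ and $\mathcal D_n(Q)$ is nonempty, its members contained in $B(z_Q,\ell(Q)/8)$ cover $B(z_Q,\ell(Q)/16)$. Call these members *central*. Their total measure is at least $c_1\mu(Q)$, for a structural $c_1\in(0,1)$.

Choose $\varepsilon$ with $\beta:=\varepsilon^{1/4}+\sqrt{1-c_1}<1$. Take $n,N$ from Lemma 4.2, and put $m=2N$.

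Given a tree of type $(m,\Lambda)$, set $\omega(R)=\det(\mathcal E_R(f_i,f_j))^{1/m}$. Let $Q\subset Q_0$. On $\mathbb C^m$, the form $\sum_{\text{central}}\mathcal E_R(a\cdot f)$ is at most $\mathcal E_Q(a\cdot f)$. On a subspace of dimension at least $m/2$, it is at most $\varepsilon\mathcal E_Q(a\cdot f)$. The min–max principle and Minkowski's determinant inequality give
$$\sum_{\text{central}}\omega(R)\le\varepsilon^{1/2}\omega(Q),\qquad\sum_{R\in\mathcal D_n(Q)}\omega(R)\le\omega(Q).$$
Apply Cauchy–Schwarz separately to the central cubes and to the others:
$$\sum_{R\in\mathcal D_n(Q)}\sqrt{\omega(R)\mu(R)}\le\beta\sqrt{\omega(Q)\mu(Q)} .$$
On $\mathcal T$ we have $\Lambda^{-1}\mu(R)\le\omega(R)\le\Lambda\mu(R)$. By iteration, the cubes of $\mathcal T\cap\mathcal D_{jn}(Q_0)$ have total measure at most $\Lambda\beta^j\mu(Q_0)$. Choose $j$ with $\Lambda\beta^j\le\delta$ and delete them. What remains lies in $jn$ generations, so it is $Cjn$-good. ∎

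**Lemma 5.2.** *$(\mathrm G'_{m+1})$ implies $(\mathrm G_m)$.*

*Proof.* Let $\mathcal T$ and $f$ satisfy (5.1). In this proof, implicit constants may depend on $m$, $\Lambda$ and the constants in $(\mathrm G'_{m+1})$.

For $R\in\mathcal T$, let $a_R(U)\in\mathbb C^m$ minimize $\mathcal E_R(U-a\cdot f)$, and let $\rho_R(U)^2$ be the minimum. Then $\rho_R$ is a seminorm and $a_R$ is linear. Both depend only on the restriction of $DU$ to $\widehat R$. Explicitly,
$$a_R(U)=W_R^{-1}\xi_R(U),\qquad\xi_R(U)=\mu(R)^{-1}\big(\mathcal E_R(U,f_i)\big)_{i=1}^m,$$
where $W_R$ is Hermitian with spectrum in $[\Lambda^{-1},\Lambda]$. Since $f$ is harmonic, $a_R$ vanishes on $\mathcal W_0(R)$.

We need a form of Carleson's lemma. Let $\mathcal A\subset\mathcal T$ consist of subcubes of $Q$, and suppose that
$$\sum_{R\in\mathcal A,\ R\subset P}\ \sum_i\phi_R(f_i)^2\lesssim\mu(P)\qquad(P\in\mathcal T).\tag{5.2}$$
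Then
$$\sum_{R\in\mathcal A}\phi_R(a_R(U)\cdot f)^2\lesssim\mathcal E_Q(U).\tag{5.3}$$
To see this for $m\ge1$, let $\varpi=|Df|^2\nu$. On $\mathcal T$ we have $\varpi(\widehat R)\approx\mu(R)$. So $|a_R(U)|$ is bounded by a constant times the $\varpi$-average of $|DU|/|Df|$ over $\widehat R$. Now apply the dyadic Carleson embedding theorem, which holds for any measure and any family of nested or disjoint sets.

**Step 1: one layer.** *Let $Q\in\mathcal T$ and let $h$ be harmonic in $Q$. There is a family $\operatorname{ch}(Q)\subset\mathcal T$ of disjoint strict subcubes of $Q$ such that*
$$\sum_{Q'\in\operatorname{ch}(Q)}\rho_{Q'}(h)^2\le(1-\theta_0/2)\,\mathcal E_Q(h),\tag{5.4}$$
*and the layer*
$$\mathcal L(Q)=\{R\in\mathcal T:R\subset Q,\ R\text{ lies in no }Q'\in\operatorname{ch}(Q)\}$$
*is good, with a constant independent of $h$ and $Q$.*

Let $\delta>0$ be a small structural constant. For each Whitney cube $S$ of $Q$ that belongs to $\mathcal T$, put $\alpha=\Gamma_h(S^*)/\mu(S)$. Stop at the maximal $R\in\mathcal T$ with $R\subset S$ for which
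$$\text{(i)}\ \ \rho_R(h)^2\le\delta\alpha\mu(R)\qquad\text{or}\qquad\text{(ii)}\ \ \Gamma_h(R^*)>\delta^{-1}\alpha\mu(R).$$
If $\alpha=0$, we stop at $S$ by (i). By the Vitali covering lemma, the stopping cubes satisfying (ii) have total measure at most $C\delta\mu(S)$, with $C$ structural.

The cubes of $\mathcal T$ in $S$ that lie in no stopping cube form a tree. We claim that it has type $(m+1,\Lambda')$ for the functions $(f,\alpha^{-1/2}h)$, with $\Lambda'=\Lambda'(\Lambda,\delta)$. The upper bound in (5.1) holds because (ii) fails. For the lower bound, let $X^2=\mathcal E_R(a\cdot f+a'\alpha^{-1/2}h)/\mu(R)$. The failure of (i) and of (ii) gives, respectively,
$$X\ge\delta^{1/2}|a'|,\qquad X\ge\Lambda^{-1/2}|a|-\delta^{-1/2}|a'| .$$
Hence $|a|+|a'|\lesssim X$, which proves the claim.

By $(\mathrm G'_{m+1})$, this tree becomes good after deleting further cubes of total measure at most $\delta\mu(S)$. Let $\operatorname{ch}(Q)$ consist of the maximal cubes among all stopping and deleted cubes, over all $S$. Then $\mathcal L(Q)$ consists of non-interior cubes and of good trees in disjoint cubes, so it is good.

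The cubes satisfying (i) contribute at most $\delta\sum_S\Gamma_h(S^*)\le C\delta\,\mathcal E_Q(h)$ to (5.4). For small $\delta$, Lemma 4.1 applies to the other cubes of $\operatorname{ch}(Q)$, so they contribute at most $(1-\theta_0)\mathcal E_Q(h)$. This proves (5.4) once $C\delta\le\theta_0/2$.

**Step 2: the principal part.** *For every $U\in\mathcal W$,*
$$\sum_{R\in\mathcal T}\phi_R\big(U-a_R(U)\cdot f\big)^2\lesssim\mathcal E_{Q_0}(U).\tag{5.5}$$

For $P\subset Q_0$, put $Z_P=\pi_PU-\sum_{P'\in\mathcal D_1(P)}\pi_{P'}U$. Then $Z_P\in\mathcal W_0(P)$, and $Z_P$ is harmonic in each child of $P$. So the $Z_P$ are pairwise orthogonal, and
$$\pi_QU=\sum_{P\subset Q}Z_P,\qquad\sum_{P\subset Q_0}\mathcal E(Z_P)\le\mathcal E_{Q_0}(U).$$

Starting from $Q=Q_0$, apply Step 1 to
$$h_Q=U-\pi_QU-a_Q(U)\cdot f,$$
and repeat in each cube of $\operatorname{ch}(Q)$. Let $\mathcal S$ be the finite family of all cubes $Q$ so obtained. Their layers partition $\mathcal T$. For $Q\in\mathcal S$, put
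$$\Delta_Q=\pi_QU-\sum_{Q'\in\operatorname{ch}(Q)}\pi_{Q'}U,\qquad Y_Q=h_Q+\Delta_Q .$$
The $\Delta_Q$ are sums over disjoint families of the $Z_P$. Hence $\sum_{\mathcal S}\mathcal E(\Delta_Q)\le\mathcal E_{Q_0}(U)$.

For $Q'\in\operatorname{ch}(Q)$ we have
$$\mathcal E_{Q'}(h_{Q'})^{1/2}=\rho_{Q'}(U-\pi_{Q'}U)=\rho_{Q'}(Y_Q).$$
By (5.4) and the triangle inequality,
$$\Big(\sum_{Q'\in\operatorname{ch}(Q)}\mathcal E_{Q'}(h_{Q'})\Big)^{1/2}\le(1-\theta_0/2)^{1/2}\mathcal E_Q(h_Q)^{1/2}+\mathcal E(\Delta_Q)^{1/2}.$$
Take $\ell^2$ norms over $\mathcal S$, use $\mathcal E_{Q_0}(h_{Q_0})\le\mathcal E_{Q_0}(U)$, and absorb. This gives $\sum_{\mathcal S}\mathcal E_Q(h_Q)\lesssim\mathcal E_{Q_0}(U)$, and therefore
$$\sum_{Q\in\mathcal S}\mathcal E_Q(Y_Q)\lesssim\mathcal E_{Q_0}(U).\tag{5.6}$$

Let $R\in\mathcal L(Q)$. Each $Q'\in\operatorname{ch}(Q)$ is contained in $R$ or disjoint from it, so $a_R(\pi_{Q'}U)=0$. Thus $a_R(Y_Q)=a_R(U)-a_Q(U)$, and
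$$U-a_R(U)\cdot f=Y_Q-a_R(Y_Q)\cdot f+\sum_{Q'\in\operatorname{ch}(Q)}\pi_{Q'}U .$$
Since $\mathcal L(Q)$ is good, it satisfies (5.2). By goodness and (5.3), the first two terms contribute at most $C\mathcal E_Q(Y_Q)$ to the sum over $\mathcal L(Q)$. These contributions are summed by (5.6).

On $R$, the last term is a sum of certain $Z_P$ with $P\subset R$. By (2.4) and (4.1), its $\phi_R$-seminorm is at most
$$C\sum_{j\ge0}10^{-j}\Big(\sum_{P\in\mathcal D_j(R)}\mathcal E(Z_P)\Big)^{1/2}.$$
By Cauchy–Schwarz, the squares of these quantities sum over $R$ to at most $C\sum_P\mathcal E(Z_P)$. This proves (5.5).

If $m=0$, applying (5.5) below each cube of $\mathcal T$ finishes the proof. Assume now that $m\ge1$.

**Step 3: the Carleson estimate.** By Hahn–Banach there is $\gamma_R\in\mathbb C^m$ such that
$$|\langle\xi,\gamma_R\rangle|\le\phi_R\big((W_R^{-1}\xi)\cdot f\big)\le|\gamma_R||\xi|\qquad(\xi\in\mathbb C^m).$$
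By (3.6), $|\gamma_R|^2\lesssim\mu(R)$. It suffices to prove
$$\sum_{R\in\mathcal T,\ R\subset Q}|\gamma_R|^2\lesssim\mu(Q)\qquad(Q\in\mathcal T).\tag{5.7}$$
Indeed, (5.7) gives (5.2) for $\mathcal T$. Then (5.3) and (5.5), applied below each cube of $\mathcal T$, show that $\mathcal T$ is good.

Fix a unit vector $\zeta\in\mathbb C^m$. Put $g=\zeta\cdot f$ and $e(R)=\mathcal E_R(g)$, so that $e(R)\approx\mu(R)$ on $\mathcal T$. Call $R$ *aligned* if $\big|\gamma_R-|\gamma_R|\zeta\big|\le\varepsilon_1|\gamma_R|$. We will choose $\varepsilon_1,\theta>0$, independent of $\zeta$, so that the following holds.

*Claim. Each $Q\in\mathcal T$ contains disjoint cubes $Q_j\in\mathcal T$ with $\sum e(Q_j)\le(1-\theta)e(Q)$, such that $\sum|\gamma_R|^2\lesssim e(Q)$. The last sum is over the aligned $R\in\mathcal T$ that lie in $Q$ but in no $Q_j$.*

Iterating the claim gives (5.7) for aligned cubes. Finitely many choices of $\zeta$ then give (5.7) in full.

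To prove the claim, let $n$ be large and $\theta$ small, to be fixed below. Suppose first that
$$\sum_{R\in\mathcal T\cap\mathcal D_n(Q)}e(R)\le(1-\theta)e(Q).$$
Then we take these cubes as the $Q_j$. The remaining cubes contribute at most $Cn\mu(Q)$.

Otherwise, put $\lambda=10^{-n}\ell(Q)$ and $\Sigma=\{x\in Q:d(x,M\setminus Q)<\lambda\}$. The set $\Sigma$ is covered by boundary cubes in $\mathcal D_n(Q)$. The cubes of $\mathcal D_n(Q)\setminus\mathcal T$ satisfy $\sum e(R)\le\theta e(Q)$. For the boundary cubes in $\mathcal T$ we use (5.1) and (3.5). Thus
$$\Gamma_g\big(\Sigma\times[0,\lambda^2)\big)\le\big(\theta+\Lambda^2(1-c)^{\lfloor n/2\rfloor}\big)e(Q).\tag{5.8}$$

*The test function.* Let $B=B(z_Q,2\ell(Q))$, and let $c_g$ be the mean of $g(0)$ over $2B$. Set $F=\eta_B(g-c_g)$. Then $DF=Dg$ on $\widehat Q$. By (3.3), (3.4) and (5.1), $\mathcal E(F)\lesssim\Gamma_g(Q^*)\lesssim e(Q)$. Put
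$$u=F(0),\qquad u_\lambda=(1+\lambda^2H)^{-1}u,\qquad G=\operatorname{Ext}_\lambda(u_\lambda-u),\qquad\Phi=F+G .$$
Let $\chi$ be the cutoff (2.1) for $Q\setminus\Sigma$ at scale $\lambda$. By (2.3), (3.1), (3.2) and the product rule,
$$\mathcal E(\Phi)+\mathcal E((1-\chi)G)\le C_1e(Q),$$
with $C_1$ independent of $n$ and $\theta$. Since $\Phi(0)=u_\lambda$, (2.4) and (2.3) give
$$\sum_{R\subset Q}\phi_R(\Phi)^2\lesssim\ell(Q)^2\|Hu_\lambda\|^2\lesssim10^{2n}e(Q).\tag{5.9}$$

We have $\chi G\in\mathcal W_0(Q)$, and $g$ is harmonic in $Q$. Therefore
$$\mathcal E_Q(\Phi,g)=e(Q)+\mathcal E_Q((1-\chi)G,g).$$
Within $\widehat Q$, the derivative $D((1-\chi)G)$ vanishes off $\Sigma\times[0,\lambda^2)$. By (5.8) and Cauchy–Schwarz, we can fix $n$ and $\theta\le1/(16C_1)$ so that
$$\operatorname{Re}\mathcal E_Q(\Phi,g)\ge\tfrac34e(Q).$$

*The stopping cubes.* Let $Q_j$ be the maximal $R\in\mathcal T$ with $R\subset Q$ such that
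$$\operatorname{Re}\mathcal E_R(\Phi,g)<\tfrac14e(R)\qquad\text{or}\qquad\mathcal E_R(\Phi)>16C_1^2e(R).$$
For a cube of the second kind, $|\mathcal E_R(\Phi,g)|\le\mathcal E_R(\Phi)/(4C_1)$. Split $\widehat Q$ into the two kinds of boxes and the remainder. We get
$$\tfrac34e(Q)\le\tfrac14e(Q)+\tfrac14e(Q)+\big(C_1e(Q)\big)^{1/2}\Big(e(Q)-\sum_je(Q_j)\Big)^{1/2}.$$
Hence $\sum e(Q_j)\le(1-\theta)e(Q)$.

If $R\in\mathcal T$ lies in $Q$ but in no $Q_j$, then $|\xi_R(\Phi)|\le C_2$, where $C_2$ depends only on $C_1$ and $\Lambda$. Moreover,
$$\operatorname{Re}\langle\xi_R(\Phi),\zeta\rangle=\frac{\operatorname{Re}\mathcal E_R(\Phi,g)}{\mu(R)}\ge\frac1{4\Lambda}.$$
Take $\varepsilon_1=1/(8\Lambda C_2)$. If such an $R$ is aligned, then
$$\frac{|\gamma_R|}{8\Lambda}\le|\langle\xi_R(\Phi),\gamma_R\rangle|\le\phi_R(a_R(\Phi)\cdot f)\le\phi_R(\Phi)+\phi_R\big(\Phi-a_R(\Phi)\cdot f\big).$$
Square and sum, using (5.9) and (5.5) for the part of $\mathcal T$ below $Q$. This proves the claim, the lemma, and Theorem 1. ∎

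## 6. Proofs of the corollaries

### 6.1 Corollary 4

On a PI space, the $(1,2)$-Poincaré inequality improves to a $(1,p)$ inequality for some $p<2$ [KZ]. With doubling, this gives the $(q,q)$ inequalities for $q=p$ and $q=2$ [HK]. Thus (H3) holds. Lipschitz cutoffs give (H2), and (K) is trivial.

Under a lower Ricci bound, the Bishop–Gromov and Buser inequalities give (H1) and (H3) with $r_0=1$. They give $r_0=\infty$ if $\operatorname{Ric}\ge0$. Lie groups of polynomial growth are PI spaces for their control metrics. See [SC, §5.6] for these facts. ∎

### 6.2 Corollary 2

After dilating $x$, we may assume that $b$ is 1-Lipschitz. The operator $T$ generates the flow $(t,x,v)\mapsto(t+s,x+sb(v),v)$. For $z=(t,x,v)$ and $z'=(t',x',v')$, put
$$\xi(z,z')=x'-x-\tfrac12(t'-t)(b(v)+b(v')),$$
$$d(z,z')=\max\{d_\Omega(v,v'),\,|t-t'|^{1/2},\,|\xi(z,z')|^{1/3}\}.$$
If $d(z,z')=r_1$ and $d(z',z'')=r_2$, then
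$$|\xi(z,z'')-\xi(z,z')-\xi(z',z'')|\le\tfrac12(r_1^2r_2+r_1r_2^2).$$
Hence $d$ is a metric. A ball has measure $c_nr^{2+3n}\mu_\Omega(B_\Omega(v,r))$, which gives (H1).

*Cutoffs.* Fix a ball $B$ of radius less than $r_0$. Translate, shear in $x$, and rescale $t$, $x$, $b$ and $d_\Omega$. This reduces us to radius 1, centre $(0,0,v_0)$ and $b(v_0)=0$, with the same constants. Then $B\subset\{|t|<2,|x|<2\}\times B'$, where $B'=B_\Omega(v_0,2)$. A product of cutoffs in $t$, $x$ and $v$ gives (H2), because $b$ is bounded on its support.

*The Poincaré inequality.* Write $y=(t,x)$ and $\beta(v)=(1,b(v))$. Let $\bar u(y)$ be the mean of $u(y,\cdot)$ over $B'$. Let $\Xi$ be the norm on the right of (H3). Below, $C$ is a large constant and $O\subset\mathbb R^{1+n}$ is a large ball; $\sigma$ is chosen after them.

The Poincaré inequality on $\Omega$ gives $\|u-\bar u\|_{L^q(O\times B')}\lesssim\Xi$. For $|s|\le C$, write
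$$e^{sT}u-u=(e^{sT}-1)(u-w)+\int_0^se^{s'T}Tw\,ds' .$$
Together with the previous bound on an enlarged $O$, this gives
$$\int_{B'}\int_{-C}^C\|\bar u(\cdot+s\beta(v))-\bar u\|_{L^q(O)}^q\,ds\,d\mu_\Omega(v)\lesssim\Xi^q .$$

By (1.1), we can choose $v_1,\dots,v_n\in B_\Omega(v_0,1)$ successively so that $b(v_j)$ has distance at least $c_b/3$ from the span of its predecessors. Then $|\det(\beta(v_0'),\dots,\beta(v_n'))|\gtrsim1$ whenever each $v_j'$ lies within a small fixed distance of $v_j$. By doubling and Chebyshev's inequality, we may choose these points so that
$$\mu_\Omega(B')\int_{-C}^C\|\bar u(\cdot+s\beta(v_j'))-\bar u\|_{L^q(O)}^q\,ds\lesssim\Xi^q\qquad(0\le j\le n).$$
Write $y'-y=\sum s_j\beta(v_j')$, telescope $\bar u(y')-\bar u(y)$, and integrate over $y,y'\in\{|t|<2,|x|<2\}$. This bounds $\mu_\Omega(B')\iint|\bar u(y')-\bar u(y)|^q$ by a multiple of $\Xi^q$, and (H3) follows.

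*Condition (K).* We adapt [N, Lemmas 2.2 and 3.1]. After Fourier transformation in $(t,x)$, $T$ is multiplication by $i\mathsf q$, where $\mathsf q=\tau+b(v)\cdot\eta$. Put $a=|\eta|^{2/3}$.

Suppose $a^{-1/2}<r_0$. By (1.1) and the Lipschitz bound, $|\mathsf q|\gtrsim a$ on a fixed fraction of every ball of radius $2a^{-1/2}$ in $\Omega$. The Poincaré inequality, summed over a net, then gives
$$a\|g\|_{L^2(\Omega)}^2\lesssim\|\nabla g\|_{L^2(\Omega)}^2+\||\mathsf q|^{1/2}g\|_{L^2(\Omega)}^2 .$$
For the other frequencies, $a\le\lambda^{-2}$. Hence $\|a^{1/2}\hat u\|\lesssim\|u\|_\lambda$.

Let $0<\varepsilon<1$, and let $J_\varepsilon$ have symbol $i\mathsf q(\mathsf q^2+\varepsilon^2a^2)^{-1/2}$. This symbol is bounded by 1 and is $\varepsilon^{-1}a^{1/2}$-Lipschitz in $v$. Also $\mathsf q^2(\mathsf q^2+\varepsilon^2a^2)^{-1/2}\ge|\mathsf q|-\varepsilon a$. Therefore
$$\|J_\varepsilon u\|_\lambda\lesssim\varepsilon^{-1}\|u\|_\lambda,\qquad\mathfrak t(u,J_\varepsilon u)\ge\||T|^{1/2}u\|^2-C\varepsilon\|u\|_\lambda^2 .$$
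Fix $\varepsilon$ small and use Young's inequality to obtain (K). ∎

### 6.3 Corollary 3

We give $\nabla=(X_1,\dots,X_J)$ its maximal domain. The covering assumption makes the flows complete, and $T$ is the generator of the flow of $X_0$. The same assumption makes local estimates uniform over $M$.

Put $d_0=2$ and $d_j=1$ for $j\ge1$. Let $d(x,y)$ be the infimum of the $r>0$ for which a path on $[0,1]$, with velocity $\sum c_j(t)r^{d_j}X_j$ and $|c(t)|\le1$, joins $x$ to $y$.

We use the scaling theorem of Nagel, Stein and Wainger [NSW], in the form of [St, §§3.3, 3.5]. Let $n=\dim M$, and let $O$ be the unit ball of $\mathbb R^n$. For all small $r$, (H1) holds, and there is a diffeomorphism $\Phi$ from $O$ onto an open subset of $B(x,r)$, with $\Phi(0)=x$, such that:

* the density of $\Phi^*\mu$ is comparable to $\mu(B(x,r))$;
* the fields $Y_j=\Phi^*(r^{d_j}X_j)$ are bounded in every $C^k$ and satisfy Hörmander's condition, uniformly in $x$ and $r$.

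Since the $Y_j$ are bounded, $B(x,car)\subset\Phi(aO)$ for $0<a<1$. Transporting smooth Euclidean cutoffs gives (H2).

*The Poincaré inequality.* It suffices to find a uniform $a>0$ such that
$$\iint_{aO\times aO}|u(y')-u(y)|^q\,dy\,dy'\lesssim\int_O\Big(\sum_{j\ge1}|Y_ju|+|u-w|+|Y_0w|\Big)^q .\tag{6.1}$$
Fix one bracket-generating system. No submanifold of dimension less than $n$ is everywhere tangent to all the $Y_j$. By induction on the rank, there are indices $j_1,\dots,j_n$ and an arbitrarily small $t^*\in\mathbb R^n$ such that $t\mapsto\Theta_t(0)$ has rank $n$ at $t^*$, where
$$\Theta_t=e^{t_nY_{j_n}}\circ\dots\circ e^{t_1Y_{j_1}} .$$
Put $\Psi_t=\Theta_{t^*}^{-1}\circ\Theta_t$. By the inverse function theorem, there is $a>0$ such that for each $y\in aO$, the image of a small fixed neighbourhood of $t^*$ under $t\mapsto\Psi_t(y)$ contains $aO$. All paths involved stay in $\frac12O$.

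The left side of (6.1) is therefore at most $C\sup_t\|u\circ\Psi_t-u\|_{L^q(aO)}^q$, with $t$ in that neighbourhood. Telescope along the $2n$ flows, whose Jacobians are bounded above and below. A step along $Y_j$ with $j\ge1$ costs $C\|Y_ju\|_{L^q(O)}$. A step along $Y_0$ costs $C(\|u-w\|_{L^q(O)}+\|Y_0w\|_{L^q(O)})$. This proves (6.1) for the fixed system.

The same choices work for all systems that are $C^2$-close to it. The rescaled systems form a precompact family in $C^\infty_{\rm loc}(O)$, and its limit points are bracket-generating. So (6.1) is uniform, and (H3) follows.

*Condition (K).* Take $r_0\le1$. Put $\Delta=\nabla^*\nabla$ and $L_\pm=\lambda^{-2}\pm T+\Delta$. Give $W=D(T)\cap D(\Delta)$ the norm
$$\|u\|_W^2=\lambda^{-4}\|u\|^2+\|Tu\|^2+\|\Delta u\|^2 .$$
The Rothschild–Stein interior estimate [RS] (see also [BZ]) bounds $X_0u$ and $X_iX_ju$, for $i,j\ge1$, locally in $L^2$ by $u$ and $(\pm X_0-\sum_{j\ge1}X_j^2)u$. Sum it over a cover of bounded overlap. Control the lower-order terms using
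$$\operatorname{Re}\langle L_\pm u,u\rangle=\lambda^{-2}\|u\|^2+\|\nabla u\|^2.$$
We obtain $\|u\|_W\lesssim\|L_\pm u\|$ for $u\in C_c^\infty$, uniformly in $\lambda<r_0$.

Suppose $v\in L^2$ is orthogonal to $L_\pm C_c^\infty$. Then $v$ is smooth by Hörmander's theorem. Testing its equation with $\chi^2v$ gives
$$\lambda^{-2}\|\chi v\|^2\lesssim\int(|\nabla\chi|^2+|T\chi|)|v|^2 .$$
Use the smooth cutoffs (2.1), at a fixed scale, for an exhaustion by compact sets. The right side tends to zero, so $v=0$. Thus $L_\pm:W\to L^2$ is onto. It is injective by accretivity, and its inverse is uniformly bounded.

The operators $L_\pm^{-1}$ are mutually adjoint, so they also map $W^*$ boundedly to $L^2$. By interpolation they map $[L^2,W]_{1/2}^*$ to $[L^2,W]_{1/2}$. The latter space embeds uniformly in $(V,\|\cdot\|_\lambda)$, because $W$ embeds in the domains of $\lambda^{-2}+\Delta$ and $\lambda^{-2}+|T|$.

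By density, the two form operators $L_\pm:V\to V^*$ have uniformly bounded right inverses. They are mutually adjoint, so both are invertible. This is (2.2) for $A=I$, and it implies (K).

On a homogeneous group with dilations $\delta_\rho$, apply the inhomogeneous estimate to $A\circ\delta_\rho$ and $u\circ\delta_\rho$. Letting $\rho\to\infty$ gives the homogeneous estimate. ∎

**Remark.** With drift, the homogeneous estimate can fail on a group of polynomial growth, in contrast to Corollary 4. On the motion group $\mathbb R^2\times S^1$, take $X_0=(\cos v,\sin v)\cdot\nabla_x$, $X_1=\partial_v$ and $A=1$. Put $\mathsf q=\eta\cdot(\cos v,\sin v)$ and $\hat u=(1-i\mathsf q)1_{\{\varepsilon<|\eta|<2\varepsilon\}}$. Since $(i\mathsf q-\partial_v^2)(1-i\mathsf q)=\mathsf q^2$, for small $\varepsilon$ we have
$$\|H^{1/2}u\|^2\lesssim\|Hu\|\,\|u\|\lesssim\varepsilon^2\|u\|^2,\qquad\text{whereas}\qquad\||T|^{1/2}u\|^2\approx\varepsilon\|u\|^2 .$$

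## References

- [AEN] P. Auscher, M. Egert, K. Nyström, *$L^2$ well-posedness of boundary value problems for parabolic systems with measurable coefficients*, J. Eur. Math. Soc. 22 (2020).
- [AHLMT] P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, *The solution of the Kato square root problem for second order elliptic operators on $\mathbb R^n$*, Ann. of Math. 156 (2002).
- [AMR] P. Auscher, A. J. Morris, A. Rosén, *Quadratic estimates for degenerate elliptic systems on manifolds with lower Ricci curvature bounds and boundary value problems*, arXiv:2209.11529.
- [AtEN] A. Ataei, M. Egert, K. Nyström, *The Kato square root problem for weighted parabolic operators*, Anal. PDE 18 (2025).
- [BEM] L. Bandara, A. F. M. ter Elst, A. McIntosh, *Square roots of perturbed subelliptic operators on Lie groups*, Studia Math. 216 (2013).
- [BR] G. Brocchi, A. Rosén, *Global quadratic estimates for degenerate elliptic operators on cylinders*, arXiv:2607.14902.
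- [BZ] M. Bramanti, M. Zhu, *$L^p$ and Schauder estimates for nonvariational operators structured on Hörmander vector fields with drift*, Anal. PDE 6 (2013).
- [Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).
- [Chr] M. Christ, *A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral*, Colloq. Math. 60/61 (1990).
- [CM] T. H. Colding, W. P. Minicozzi II, *Harmonic functions on manifolds*, Ann. of Math. 146 (1997).
- [Ha] M. Haase, *The Functional Calculus for Sectorial Operators*, Birkhäuser, 2006.
- [HK] P. Hajłasz, P. Koskela, *Sobolev met Poincaré*, Mem. Amer. Math. Soc. 145 (2000).
- [Hy] M. Hyde, *Quantitative harmonic approximations and Dorronsoro's Theorem in metric measure spaces*, arXiv:2603.17590.
- [HyK] T. Hytönen, A. Kairema, *Systems of dyadic cubes in a doubling metric space*, Colloq. Math. 126 (2012).
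- [Kl] B. Kleiner, *A new proof of Gromov's theorem on groups of polynomial growth*, J. Amer. Math. Soc. 23 (2010).
- [KZ] S. Keith, X. Zhong, *The Poincaré inequality is an open ended condition*, Ann. of Math. 167 (2008).
- [N] K. Nyström, *The kinetic Kato square root problem*, arXiv:2611.03104.
- [NSW] A. Nagel, E. M. Stein, S. Wainger, *Balls and metrics defined by vector fields I*, Acta Math. 155 (1985).
- [Ro] A. Rosén, *A local $Tb$ theorem for matrix weighted paraproducts*, Rev. Mat. Iberoam. 32 (2016).
- [RS] L. P. Rothschild, E. M. Stein, *Hypoelliptic differential operators and nilpotent groups*, Acta Math. 137 (1976).
- [SC] L. Saloff-Coste, *Aspects of Sobolev-Type Inequalities*, Cambridge University Press, 2002.
- [St] B. Street, *Maximal Subellipticity*, De Gruyter, 2023.
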